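# Quasi-Equilibrium Domains and the Duration of Aging in the Glauber Dynamics of the Sherrington-Kirkpatrick Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The heat-bath dynamics of the SK model with $N$ spins is analyzed rigorously at fixed temperature. At zero field and every $T<T_{\rm c}$, a quenched system remains asymptotically singular to equilibrium for any $o(N)$ Monte Carlo steps per spin. At every size there is a tree of phase-space domains on which the slow modes are nearly constant, and the state at most large ages is close to a mixture of long-lived Gibbs states restricted to these domains. At most ages $t_{\rm w}$, the fluctuation-dissipation theorem holds for $t\ll t_{\rm w}/N$.

## 1. Introduction

Aging in spin glasses is often pictured as equilibration over ever larger regions of phase space. Yoshino, Hukushima and Takayama [1] gave numerical support for this picture by diagonalizing the Glauber dynamics of the Sherrington-Kirkpatrick (SK) model with 8 to 12 spins. They observed slow modes that are nearly constant on basins, and a hierarchical merging of basins into quasi-equilibrium domains. Their simulations also obeyed the fluctuation-dissipation theorem (FDT) at lags short compared with the age.

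Theory has covered parts of this picture. Hierarchies of metastable sets are known for a fixed state space in limits such as $T\to0$ [2], and slow modes define metastable phases when a gap separates them from the remaining modes [3]. Liu et al. [4] proved that every reversible chain becomes locally stationary, and suggested that such laws might be close to Gibbs measures restricted to metastable sets. The entropy-production bound of Cugliandolo, Dean and Kurchan [5] gives the FDT for $t\ll t_{\rm w}^{1/2}$ when nothing is assumed about the decay of the free energy.

For the SK model itself, mixing is exponentially slow from the worst initial state at sufficiently low temperature [6]. It takes at least a stretched-exponential time from a fixed, Gibbs-typical state at every $T<T_{\rm c}$ [7]. Both kinds of initial state depend on the couplings, so neither result concerns a quench. The obstruction to stable samplers of [8] does not seem to reach Glauber dynamics beyond times of order $\log N$, as noted in [6].

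We prove that equilibration after a quench takes a time at least of order $N$ throughout the zero-field spin-glass phase (§3.1). We then construct the hierarchy of domains for all $N$ and $T$, with no assumption on the spectrum (§3.2), and enlarge the FDT window (§3.3).

## 2. Model

For $N\ge3$ Ising spins let
$$\mathcal H=-\sum_{i<j}J_{ij}\sigma_i\sigma_j-h\sum_i\sigma_i ,$$
where the $J_{ij}$ are independent centered Gaussians of variance $1/N$, so that $T_{\rm c}=1$. Write $\beta=1/T$ and $\pi=e^{-\beta\mathcal H}/Z(J)$. Brackets $\langle\cdot\rangle$ average over independent samples (replicas) from $\pi$. The overlap is $Q(\sigma,\sigma')=\sigma\cdot\sigma'/N$.

Each spin is resampled at rate one, so time is measured in Monte Carlo steps per spin. The rate between neighboring configurations is
$$W(\alpha\to\alpha')=\frac{\pi(\alpha')}{\pi(\alpha)+\pi(\alpha')} .$$
Let $X_t$ be the process, $p_t$ its law, $L$ its generator and $P_t=e^{tL}$. The relaxational modes satisfy $-Lr_l=z_lr_l$ and are orthonormal in $L^2(\pi)$. On an edge $\{\alpha,\alpha'\}$ put $\nabla f=f(\alpha')-f(\alpha)$ and $c=\pi(\alpha)W(\alpha\to\alpha')$. The Dirichlet form is
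$$\mathcal E(f,g)=-(f,Lg)_\pi=\sum_{\rm edges}c\,\nabla f\,\nabla g .$$

The indicator of aging of [1] is $R_t=p_t/\pi$. It solves $\partial_tR_t=LR_t$. The relative entropy $S(t)={\rm KL}(p_t\|\pi)$ is the excess free energy divided by $T$, and it obeys
$$0\le S(t)\le\Lambda,\qquad -S'(t)=\mathcal E(R_t,\log R_t)\ge4\,\mathcal E(\sqrt{R_t},\sqrt{R_t}). \tag{2.1}$$
Here $\Lambda=\log(1/\min\pi)$. Since
$$2<N\log2\le\Lambda\le N(\log2+\beta\|J\|_{\rm op}+2\beta|h|),$$
$\Lambda$ is of order $N$ with probability tending to one.

## 3. Analysis

### 3.1 Duration of Aging after a Quench

**Theorem 1.** *Let $h=0$ and $T<1$, and let the initial law be independent of $J$. There is $v=v(T)>0$ such that, for all large $N$ and all $t$ with $\delta:=\sqrt{(1+t)/N}\le v/4$,*
$$\mathbb E\,\|p_t-\pi\|_{\rm TV}\ge1-\delta\Big(1+\frac{32}{v^2}\log\frac1\delta\Big),\qquad \mathbb E\,S(t)\ge\frac{v^2}{32\,\delta}.$$

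Thus the distance from equilibrium tends to its maximal value whenever $t=o(N)$.

The proof compares what a configuration reveals about the couplings. Given the other components of $J$, a Gibbs sample pins its own energy far more tightly than a trajectory of length $o(N)$ can.

*Proof.* For a configuration $\alpha$ let $U^\alpha_{ij}=2\alpha_i\alpha_j/(\beta N^2)$. Replacing $J$ by $J+xU^\alpha$ adds $x(Q(\alpha,\sigma)^2-1/N)$ to $-\beta\mathcal H(\sigma)$. Define
$$\begin{aligned}\Phi_x(J,\alpha)&=\log Z(J+xU^\alpha)+\log Z(J-xU^\alpha)-2\log Z(J)\\&=\log\big[\langle e^{xQ(\alpha,\cdot)^2}\rangle\langle e^{-xQ(\alpha,\cdot)^2}\rangle\big]\ \ge0 .\end{aligned}$$

*Step 1: $\Phi_x$ is large at a Gibbs sample $\sigma$.* Given $\sigma=\alpha$, the density of $J$ is proportional to $e^{F(J)}/Z(J)$, where
$$F(J)=\sum_{i<j}\Big(-\frac N2J_{ij}^2+\beta J_{ij}\alpha_i\alpha_j\Big).$$
Hence
$$\ell(x):=\log\mathbb E[e^{-\Phi_x/2}\mid\sigma=\alpha]={\rm const}+\log\int\frac{e^{F(J)}\,dJ}{\sqrt{Z(J+xU^\alpha)Z(J-xU^\alpha)}} .$$
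Since $\log Z$ is convex, the integrand is jointly log-concave in $(J,x)$. Marginals of log-concave functions are log-concave [9], so $\ell$ is concave. Also $\ell(0)=0$, and gauge symmetry makes $\ell$ independent of $\alpha$.

Let $V\le1/4$ be the Gibbs variance of $Q(\alpha,\cdot)^2$. Then
$$e^{\Phi_1}=\big\langle\cosh\big(Q(\alpha,\sigma^1)^2-Q(\alpha,\sigma^2)^2\big)\big\rangle\ge1+V,$$
so $e^{-\Phi_1/2}\le1-V/4$. It follows that $\ell(1)\le-v_N/4$, where $v_N=\mathbb E\langle Q_{12}^4-Q_{12}^2Q_{13}^2\rangle$.

The Ghirlanda-Guerra identity for the squared overlap holds in the unperturbed SK model [10]:
$$\mathbb E\langle Q_{12}^2Q_{13}^2\rangle=\tfrac12\mathbb E\langle Q_{12}^4\rangle+\tfrac12(\mathbb E\langle Q_{12}^2\rangle)^2+o(1).$$
Thus $v_N=\frac12{\rm Var}(Q_{12}^2)+o(1)$. By the lemma in the Appendix, $v_N\ge v$ for some $v\in(0,1/4]$ and all large $N$. Concavity now gives
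$$\mathbb E\,e^{-\Phi_x(J,\sigma)/2}\le e^{-vx/4}\qquad(x\ge1). \tag{3.1}$$

*Step 2: $\Phi_x$ is small at $X_t$.* Condition on the initial state and on the times, sites and outcomes of all $n$ updates up to time $t$. This fixes $\alpha=X_t$. The conditional density of $J$ is proportional to its Gaussian density times one factor $e^{\pm\beta h_i}/2\cosh\beta h_i$ per update. Here $h_i$ is the local field at that update, a linear function of $J$.

Write $J=J^\perp+uU^\alpha$ with $J^\perp$ orthogonal to $U^\alpha$, and condition also on $J^\perp$. Let $\rho(u)$ be the resulting density. The Gaussian factor contributes at most $2/(\beta^2N)$ to $(-\log\rho)''$. Each update contributes at most $4/N^2$, because $|\partial_u(\beta h_i)|\le2/N$. Therefore
$$0<(-\log\rho)''\le\kappa:=\frac2N+\frac{4n}{N^2}.$$
If $u_0$ is the mode, then $\rho(u)\ge\rho(u_0)e^{-\kappa(u-u_0)^2/2}$. Integration gives $\sup\rho\le\sqrt\kappa/2$.

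The function $\varphi(u)=\log Z(J^\perp+uU^\alpha)+u/N$ is convex with $0\le\varphi'\le1$. Hence
$$\int[\varphi(u+x)+\varphi(u-x)-2\varphi(u)]\,du=x^2\int\varphi''\,du\le x^2 .$$
The integrand on the left is $\Phi_x\ge0$. Since $\mathbb En=Nt$, we obtain
$$\mathbb E\,\Phi_x(J,X_t)\le\tfrac12x^2\,\mathbb E\sqrt\kappa\le x^2\delta . \tag{3.2}$$

*Step 3: comparison.* Split according to whether $\Phi_x>vx/4$. Markov's inequality with (3.1) and (3.2) gives
$$\mathbb E\sum_\alpha\min(p_t(\alpha),\pi(\alpha))\le\frac{4x\delta}v+e^{-vx/8}.$$
The choice $x=(8/v)\log(1/\delta)$ proves the first claim.

Next, $\mathbb ES(t)$ is the relative entropy of the law of $(J,X_t)$ with respect to that of $(J,\sigma)$. Its variational formula, with test function $-\Phi_x/2$, gives $\mathbb ES(t)\ge vx/4-x^2\delta/2$. Take $x=v/(4\delta)\ge1$. ∎

Step 2 is unchanged if the updates use any schedule of temperatures not below $T$, chosen independently of $J$. The theorem therefore covers simulated annealing as well.

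### 3.2 Slow Modes and the Tree of Quasi-Equilibrium Domains

From now on $J$, $T>0$ and $h$ are arbitrary and fixed. Choose a number of levels $n$, and consider the time scales $\tau=2,4,\dots,2^n$. Let
$$K_\tau=(1-\tau L)^{-1}=\int_0^\infty\tau^{-1}e^{-u/\tau}P_u\,du .$$
Attach independent unit exponential variables $\xi_\gamma$ to the configurations, and define labels
$$Y_\tau(\alpha)=\arg\min_\gamma\ \xi_\gamma/K_\tau(\alpha,\gamma).$$
Then $Y_\tau(\alpha)$ has law $K_\tau(\alpha,\cdot)$. Two configurations belong to the same *domain of level $\tau$* if their labels agree at every level $\tau'\ge\tau$.

Domains can only merge as $\tau$ grows, so they form a tree. This tree does not depend on the initial law. Let $\Pi_\tau$ denote the Gibbs average within each domain.

The labeling is a form of correlated sampling, and intersecting partitions across scales is standard in metric embedding [11]. The use of entropy increments to compare nearby transition kernels follows [12].

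**Theorem 2.** *In the following, averages include the variables $\xi_\gamma$. In (b) and (c) the initial law is arbitrary, and the age $t$ is uniform in $[t_{\rm w},2t_{\rm w}]$.*

*(a) Slow modes are nearly constant on domains. For every function $g$,*
$$\mathbb E\|g-\Pi_\tau g\|_\pi^2\le2\tau\,\mathcal E(g,g).$$
*In particular, $\mathbb E\|r_l-\Pi_\tau r_l\|_\pi^2\le2\tau z_l$.*

*(b) The domains $D$ of level $\tau$ are in quasi-equilibrium:*
$$\mathbb E\Big\|p_t-\sum_Dp_t(D)\,\pi(\cdot\mid D)\Big\|_{\rm TV}^2\le\frac{\Lambda\tau}{t_{\rm w}} .$$

*(c) Domains are long-lived. If $\tau\le t_{\rm w}/n^2$, the probability that the process leaves its level-$\tau$ domain at any moment of $[t,t+s]$ is at most $30\sqrt{\Lambda s/\tau}$.*

*(d) Configurations in one domain have nearly the same future. Draw $\alpha$ from $\pi$, and $\alpha'$ from $\pi$ restricted to the level-$\tau$ domain of $\alpha$. For every $u>0$,*
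$$\mathbb E\|P_u(\alpha,\cdot)-P_u(\alpha',\cdot)\|_{\rm TV}^2\le\frac{\tau N\log2}{u}.$$

Single configurations would satisfy (b), and the whole space would satisfy (c). The point is that one tree satisfies both, for every initial law and across all its levels.

For example, let $n\le\sqrt N$, and take a level $\tau\simeq\epsilon^2t_{\rm w}/\Lambda$ with $\epsilon$ small. Up to a mean error $O(\epsilon)$, the state is then a mixture of restricted Gibbs measures that confine the process for a time $\epsilon^4t_{\rm w}/\Lambda^2$. Exponentially long ages are covered by taking $n$ of order $N$, at the cost of one more factor of $N$.

*Proof.* (a) The function $\alpha\mapsto(K_\tau g)(Y_\tau(\alpha))$ is constant on domains, and $\Pi_\tau g$ is the best such approximation to $g$. By reversibility,
$$\mathbb E\|g-\Pi_\tau g\|_\pi^2\le\sum_{\alpha,\gamma}\pi(\alpha)K_\tau(\alpha,\gamma)\,[g(\alpha)-K_\tau g(\gamma)]^2=\|g\|_\pi^2-\|K_\tau g\|_\pi^2 .$$
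Expand in modes and use $1-(1+\tau z)^{-2}\le2\tau z$.

(b) Let $g=\sqrt{R_t}$, and draw $\alpha,\alpha'$ as in (d). For a fixed tree, Cauchy-Schwarz gives
$$\|R_t-\Pi_\tau R_t\|_{L^1(\pi)}\le\mathbb E_{\alpha,\alpha'}|g(\alpha)^2-g(\alpha')^2|\le2\sqrt2\,\|g-\Pi_\tau g\|_\pi .$$
The left side is twice the distance in (b). By (a) and (2.1), the mean squared distance at age $t$ is at most $-\tau S'(t)$. Now average over $t$.

(c) We may assume $\eta:=\Lambda s/\tau\le1$. Fix $t$ and a level $\tau'\ge\tau$, and write $K=K_{\tau'}$. Let $k^+(\gamma)$ and $k^-(\gamma)$ be the supremum and infimum of $K(X_{t+u},\gamma)$ over $0\le u\le s$.

The label equals $\gamma$ throughout this interval if $\xi_\gamma/k^-(\gamma)<\xi_{\gamma'}/k^+(\gamma')$ for all $\gamma'\ne\gamma$. These events are disjoint. Given the path, the label is therefore constant with probability at least $\sum k^-/\sum k^+$.

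To control this ratio, consider
$$M_u(\gamma)=e^{-u/\tau'}K(X_{t+u},\gamma)+\frac1{\tau'}\int_0^ue^{-a/\tau'}\mathbf 1\{X_{t+a}=\gamma\}\,da .$$
This is the conditional law, given the path up to $t+u$, of the position at an independent exponential time of mean $\tau'$ after $t$. It is thus a martingale of probability vectors. Its coordinatewise extremes $M^\pm$ over $[0,s]$ satisfy
$$\sum k^+\le e^{s/\tau'}\sum M^+,\qquad\sum k^-\ge\sum M^--\frac s{\tau'},\qquad\sum M^-\le1\le\sum M^+ .$$
Put $m_\pm=\mathbb E\sum M^\pm$. The label then changes with probability at most $m_+-m_-+2s/\tau'$.

We use an inequality of Harremoës [13]. If $Z$ is a positive martingale with $Z_0=1$, and $m$ is the mean of its supremum or of its infimum over $[0,s]$, then
$$m-1-\log m\le\mathbb E[Z_s\log Z_s].$$
(For either extreme $Z^*$, integrating Doob's inequality gives $m-1\le\mathbb E[Z_s\log Z^*]$. Jensen's inequality bounds this by $\mathbb E[Z_s\log Z_s]+\log m$.)

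Apply it to $Z_u=M_u(\gamma)/M_0(\gamma)$, with $\gamma$ drawn from $M_0$ independently of the subsequent motion. With $I=\mathbb E\,{\rm KL}(M_s\|M_0)$, this yields
$$m_-\ge1-\sqrt{2I},\qquad m_+\le1+\sqrt{2I}+2I .$$

Let $d(t)=\mathbb E\,{\rm KL}(K(X_t,\cdot)\|\pi)\in[0,\Lambda]$. The martingale property and convexity of relative entropy give
$$I=\mathbb E\,{\rm KL}(M_s\|\pi)-d(t)\le d(t+s)-d(t)+\Lambda s/\tau' .$$
The difference telescopes when averaged over $t$. For $\tau'=2^j\tau$, the average $\bar I$ therefore satisfies
$$\bar I\le\frac{\Lambda s}{t_{\rm w}}+\frac{\Lambda s}{\tau'}\le\eta\,(n^{-2}+2^{-j})\le2 .$$
By Jensen's inequality, this label changes with probability at most $4\sqrt{2\bar I}+2s/\tau'$. Summing over at most $n$ values of $j\ge0$ gives
$$4\sqrt{2\eta}\,\Big(1+\sum_{j\ge0}2^{-j/2}\Big)+\frac{4s}\tau\le30\sqrt\eta .$$

(d) Let $R^\gamma_u$ and $S_\gamma(u)$ refer to the process started at $\gamma$. Reversibility gives $P_u(\alpha,\gamma)=\pi(\gamma)R_u^\gamma(\alpha)$. Hence the squared distance is at most
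$$\sum_\gamma\pi(\gamma)\Big(\sqrt{R^\gamma_u(\alpha)}-\sqrt{R_u^\gamma(\alpha')}\Big)^2 .$$
By (a) and (2.1), its mean is at most $-\tau\sum_\gamma\pi(\gamma)S_\gamma'(u)$. The distance is nonincreasing in $u$. Integrate from time zero and use $\sum_\gamma\pi(\gamma)S_\gamma(0)\le N\log2$. ∎

Theorem 2 uses only detailed balance. The spin-glass phase enters through the height of the tree. For $h=0$, $T<1$ and $u=\exp(N^{1/10000})$, it is proved in [7] that the Gibbs mass of states with $\|P_u(\alpha,\cdot)-\pi\|_{\rm TV}>1/4$ tends to one in probability. For $\alpha\in D$, this distance is at most $1-\pi(D)$ plus the average over $\alpha'$ of the distance in (d). So, with high probability, no domain of level $\tau=o(u/N)$ has Gibbs weight above $3/4+o(1)$.

### 3.3 Aging and Response to a Field

Let $A$ and $B$ be observables with $|A|,|B|\le1$. Add $-\epsilon B$ to the Hamiltonian from time $t_{\rm w}$ onward, and let $\chi=\partial_\epsilon\mathbb EA(X_{t_{\rm w}+t})|_{\epsilon=0}$. The violation of the FDT is
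$$\mathcal V=T\chi-\mathbb E\big[A(X_{t_{\rm w}+t})\big(B(X_{t_{\rm w}+t})-B(X_{t_{\rm w}})\big)\big].$$

**Theorem 3.** *For every initial law, with $\Delta=S(t_{\rm w})-S(t_{\rm w}+t)$,*
$$|\mathcal V|\le\sqrt{\frac\Delta2}+\frac{e\Lambda t}{2t_{\rm w}} .$$
*If $\Lambda t\le t_0$, the average of $|\mathcal V|$ over $t_{\rm w}\in[t_0,2t_0]$ is at most $3\sqrt{\Lambda t/t_0}$.*

*Proof.* For $0\le s\le t$ write $R=R_{t_{\rm w}+s}$ and $u=P_{t-s}A$. On an edge put $\theta=W(\alpha\to\alpha')$ and
$$\bar f=(1-\theta)f(\alpha)+\theta f(\alpha'),\qquad\hat f=\theta f(\alpha)+(1-\theta)f(\alpha').$$
Then $\nabla(fg)=\bar f\,\nabla g+\hat g\,\nabla f$. Since $\partial_\epsilon W(\alpha\to\alpha')=\beta\theta(1-\theta)\nabla B$, Duhamel's formula gives
$$T\chi=\int_0^t\sum_{\rm edges}c\,\bar R\,\nabla B\,\nabla u\,ds .$$
The correlation term in $\mathcal V$ is the integral of $\partial_s(RB,u)_\pi=\mathcal E(RB,u)-\mathcal E(R,Bu)$. Subtracting, we obtain
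$$\mathcal V=\int_0^t\mathcal E(R,Bu)\,ds-\int_0^t\sum_{\rm edges}c\,\hat B\,\nabla R\,\nabla u\,ds . \tag{3.3}$$

By Cauchy-Schwarz, the square of the second term is at most
$$\int_0^t\mathcal E(\sqrt R,\sqrt R)\,ds\ \cdot\ 2\int_0^t\sum_{\rm edges}c\,\big(R(\alpha)+R(\alpha')\big)(\nabla u)^2\,ds .$$
The first integral is at most $\Delta/4$. The second is the expected quadratic variation of the martingale $P_{t-s}A(X_{t_{\rm w}+s})$, so it is at most one however large $t$ is. This gives the term $\sqrt{\Delta/2}$.

In the first term of (3.3), $|\mathcal E(R,Bu)|\le\|\partial_sp_{t_{\rm w}+s}\|_1$. To bound this norm, take $|\phi|\le1$ and consider the entire function $G(\zeta)=(e^{\zeta L}R_0,\phi)_\pi$. It is bounded by $1$ on the positive axis, and by $\|R_0\|_\pi\le e^{\Lambda/2}$ for ${\rm Re}\,\zeta\ge0$. The three-lines theorem in the variable $\log\zeta$ gives, in that half-plane,
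$$|G(\zeta)|\le\exp\big(\tfrac12\Lambda\,|\sin\arg\zeta|\big).$$
Thus $|G|\le e$ on the disc of radius $2a/\Lambda$ about any $a>0$. Cauchy's estimate yields $\|\partial_ap_a\|_1\le e\Lambda/(2a)$, which proves the first claim.

The average of $\Delta$ over $t_{\rm w}\in[t_0,2t_0]$ telescopes to at most $\Lambda t/t_0$. The second claim follows. ∎

To recover the experiment simulated in [1], take $h=0$, a uniform initial law and $A=B=\sigma_i$. Off-diagonal responses have zero disorder average by gauge symmetry. The disorder-averaged linear response of the magnetization to a uniform field therefore equals $(1-C)/T$ within the stated error, where $C$ is the spin autocorrelation. This holds for $\pm J$ couplings too.

The bound of [5], derived for Langevin dynamics, gives a violation of order $\sqrt{t\Delta/N}$. Theorem 3 has $\sqrt\Delta$ in its place. Its window $t\ll t_{\rm w}/N$ is wider than $t\ll t_{\rm w}^{1/2}$ once $t_{\rm w}\gg N^2$, and reaches $t_{\rm w}^{1-o(1)}$ at superpolynomial ages.

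In summary, the hierarchy of quasi-equilibrium domains and the FDT regime seen in [1] hold at every size and temperature, up to polynomial factors of $N$ in the time scales. Below $T_{\rm c}$ and at zero field, equilibration after a quench needs a time at least of order $N$. We do not claim that the domains are unions of zero-temperature basins. Nor do we show that the uniform quench is still out of equilibrium at the ages $t_{\rm w}\gg N^2$ where Theorem 2 becomes informative, although its equilibration time is expected to be stretched-exponential (see [6]).

## Appendix: The Squared Overlap Fluctuates

**Lemma.** *For $h=0$ and $T<1$, $\liminf_N{\rm Var}(Q_{12}^2)>0$ under $\mathbb E\langle\cdot\rangle$.*

Statements of this kind go back to Pastur and Shcherbina [14], and Aronow and Lopatto [15] study the overlap structure in much greater detail. We claim no novelty for the lemma and give a direct proof.

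*Proof.* Suppose that $|Q_{12}|\to q$ in probability along a subsequence, with $q$ constant. We show that along it, with $z$ standard Gaussian,
$$\liminf\frac1N\mathbb E\log Z\ge{\rm RS}(q):=\mathbb E\log2\cosh(\beta\sqrt q\,z)+\frac{\beta^2}4(1-q)^2. \tag{A.1}$$

This is a contradiction. The left side is the minimum of the Parisi functional [16], while ${\rm RS}(q)$ is its value at the point mass at $q$. Every minimizer has $0$ in its support [17, Theorem 1], so $q=0$. But ${\rm RS}(a)={\rm RS}(0)+\beta^2(1-\beta^2)a^2/4+O(a^3)$, so the point mass at $0$ is not a minimizer when $\beta>1$.

Assume first that $q>0$.

*Step 1: removing signs.* By the Dovbysh-Sudakov representation [18], the off-diagonal entries of any limiting overlap array are inner products of independent samples from a random measure on a Hilbert space. By continuity, $|x\cdot x'|=q$ for all $x,x'$ in its support, including $x=x'$. Hence $x'=\pm x$, and $Q_{12}Q_{23}Q_{31}\to q^3$ in probability.

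Fix a reference replica $\rho^0$. Put $\tilde\sigma=\sigma\,{\rm sgn}\,Q(\sigma,\rho^0)$ and $m=\langle\tilde\sigma\rangle$. Then $Q(\tilde\sigma^1,\tilde\sigma^2)\to q$. Consequently $\tilde\sigma\cdot m/N$ and $|m|^2/N$ tend to $q$, and the covariance matrix of $\tilde\sigma$ has mean squared Frobenius norm $o(N^2)$.

*Step 2: local magnetizations.* Let $\pi'$ be the Gibbs measure with spin $N$ removed, and let $g(x)=\sum_{j<N}J_{Nj}x_j$. The density of $\pi'$ with respect to the marginal of $\pi$ is at most $\langle\cosh\beta g\rangle'$, whose mean is bounded. Step 1 therefore applies to replicas from either measure.

In particular, replacing $\rho^0$ by a sample from $\pi'$ changes $|m_N|$ by $o(1)$ in probability. Use this reference to define $\tilde\sigma$ and $m'=\langle\tilde\sigma\rangle'$, and put $a_\pm=\langle e^{\pm\beta g(\tilde\sigma)}\rangle'$. Then
$$a_\pm-e^{\pm\beta g(m')+\beta^2(1-q)/2}\to0\quad\text{in }L^2,$$
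because both second moments and the mixed moment tend to $e^{\beta^2(1+q)}$.

Since $|m_N|=|a_+-a_-|/(a_++a_-)+o(1)$, it converges in law to $|\tanh(\beta\sqrt q\,z)|$. By symmetry of the sites, $q=\mathbb E\tanh^2(\beta\sqrt q\,z)$.

*Step 3: an entropy bound.* Write $\mathsf H$ and $\mathsf I$ for entropy and mutual information, and $b(x)$ for the entropy of a spin of mean $x$. We claim that
$$\mathsf H(\sigma\mid J)\ge N\,\mathbb Eb(m_N)-\frac{\beta^2N}4(1-q)^2-o(N). \tag{A.2}$$

Give the symmetric matrix $J$ independent centered Gaussian diagonal entries of variance $2/N$. This leaves $\pi$ unchanged and makes the density of $J$ proportional to $e^{-N{\rm tr}J^2/4}$. Take further replicas $\rho^1,\dots,\rho^k$ and an independent standard Gaussian vector $\zeta$. Set
$$w=\frac1k\sum_{l=1}^k\tilde\rho^{\,l},\qquad y=Jw+\epsilon\zeta,\qquad\rho=(\rho^0,\dots,\rho^k).$$
Given $J$, the sample $\sigma$ is independent of $(\rho,y)$. Therefore
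$$\mathsf H(\sigma\mid J)=\mathsf H(\sigma\mid\rho,y)-\mathsf I(\sigma;J\mid\rho,y).$$

Consider the mutual information first. Let $P$ project onto $w^\perp$, and put $\lambda=1+|w|^2/(N\epsilon^2)$. Since $\log Z$ is convex, the negative log-density of $J$ given $(\rho,y)$ has Hessian, in a symmetric direction $M$, at least
$$\frac N2\|M\|_F^2+\frac{|Mw|^2}{\epsilon^2}\ge\frac N2\big(\|PMP\|_F^2+\lambda\|M-PMP\|_F^2\big).$$
Conditioning also on $\sigma$ tilts this density by $\pi(\sigma)$. The logarithmic gradient of the tilt is $\beta\Sigma/2$, where $\Sigma=\sigma\sigma^{\sf T}-\langle\sigma\sigma^{\sf T}\rangle$. The Bakry-Émery logarithmic Sobolev inequality gives
$$\mathsf I(\sigma;J\mid\rho,y)\le\frac{\beta^2}{4N}\mathbb E\Big[\|P\Sigma P\|_F^2+\frac{\|\Sigma\|_F^2}\lambda\Big]\le\frac{\beta^2}{4N}\mathbb E\Big[|P\sigma|^4+\frac{N^2}\lambda\Big].$$
By Step 1, $|w|^2/N\to q_k:=q+(1-q)/k$ and $|w\cdot\sigma|/N\to q$. Thus
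$$\mathsf I(\sigma;J\mid\rho,y)\le\frac{\beta^2N}4\Big[\Big(1-\frac{q^2}{q_k}\Big)^2+\frac{\epsilon^2}q\Big]+o(N). \tag{A.3}$$

For the entropy term, round each $y_i$ to a grid of spacing $\eta$, obtaining $[y]$. The oscillation of the Gaussian noise log-density over the occupied grid cell has mean at most $\eta(\epsilon+\eta)/\epsilon^2$. Comparison with the uniform law on that cell gives
$$\mathsf I(\sigma;y\mid\rho,[y])\le\mathsf I(J;y\mid\rho,[y])\le N\eta(\epsilon+\eta)/\epsilon^2. \tag{A.4}$$

Group the sites into classes according to $(\rho_i^0,\dots,\rho_i^k,[y_i])$. Given $(\rho,[y])$, the law of $\sigma$ is invariant under permutations within classes. If we also condition on the class magnetizations $\bar\sigma_a$, it becomes uniform. A class of size $N_a$ then contributes entropy at least $N_ab(\bar\sigma_a)-\log(N+1)$.

Keep only the boundedly many classes with $|[y_i]|\le y_0$. Since $\mathbb E|y|^2=O(N)$, this discards an expected fraction $O(y_0^{-2})$ of the sites. As $b$ is even, we may replace $\sigma$ by $\tilde\sigma$. By the covariance bound in Step 1, $\sum_{i\in a}(\tilde\sigma_i-m_i)=o(N)$ in probability for each retained class. Continuity and concavity of $b$ now give
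$$\mathsf H(\sigma\mid\rho,[y])\ge N\,\mathbb Eb(m_N)-O(Ny_0^{-2})-o(N). \tag{A.5}$$

Combine (A.3)–(A.5). After $N\to\infty$, let $y_0\to\infty$, $\eta\to0$, $\epsilon\to0$ and $k\to\infty$, in that order. This proves (A.2).

If $q=0$, set $m=0$ and use no conditioning. Gauge symmetry gives $\mathsf H(\sigma)=N\log2$, and the same logarithmic Sobolev inequality gives $\mathsf I(\sigma;J)\le\beta^2N/4$. So (A.2) holds in this case too.

*Step 4: the free energy.* Gaussian integration by parts gives
$$\mathbb E\log Z=\mathsf H(\sigma\mid J)+\frac{\beta^2N}2\big(1-\mathbb E\langle Q_{12}^2\rangle\big)$$
and, using the equation for $q$ in Step 2,
$$\mathbb Eb\big(\tanh(\beta\sqrt q\,z)\big)=\mathbb E\log2\cosh(\beta\sqrt q\,z)-\beta^2q(1-q).$$
Together with (A.2), these yield (A.1). ∎

## References

1. H. Yoshino, K. Hukushima and H. Takayama, arXiv:cond-mat/9611230.
2. J. Beltrán and C. Landim, arXiv:1009.4090.
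3. B. Gaveau and L. S. Schulman, J. Math. Phys. **39** (1998), 1517.
4. K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu, arXiv:2405.20849.
5. L. F. Cugliandolo, D. S. Dean and J. Kurchan, Phys. Rev. Lett. **79** (1997), 2168.
6. M. Sellke, arXiv:2511.22621.
7. OpenAI, *Stretched-exponential barriers for typical SK initial states*, preprint (2026), github.com/openai/math.
8. A. El Alaoui, A. Montanari and M. Sellke, arXiv:2203.05093.
9. A. Prékopa, Acta Sci. Math. (Szeged) **34** (1973), 335.
10. D. Panchenko, C. R. Math. Acad. Sci. Paris **348** (2010), 189.
11. J. Kleinberg and É. Tardos, J. ACM **49** (2002), 616; J. Fakcharoenphol, S. Rao and K. Talwar, J. Comput. Syst. Sci. **69** (2004), 485.
12. I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Ann. Probab. **43** (2015), 2332.
13. P. Harremoës, Statist. Probab. Lett. **78** (2008), 2776.
14. L. A. Pastur and M. V. Shcherbina, J. Stat. Phys. **62** (1991), 1.
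15. P. M. Aronow and P. Lopatto, arXiv:2609.17442.
16. M. Talagrand, Ann. of Math. **163** (2006), 221.
17. A. Auffinger and W.-K. Chen, arXiv:1303.3573.
18. D. Panchenko, *The Sherrington-Kirkpatrick Model* (Springer, 2013).
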